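# Analyticity and decay of correlations for long-range quantum spin chains at every temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a quantum spin chain has no thermal phase transition when its interaction has a finite first moment in the diameter and an exponential moment in the number of sites. At every positive temperature the partition function has a zero-free complex neighbourhood that does not depend on the volume, and the free energy is analytic. The result covers all exponentially decaying interactions, a case left open by Pérez-García and Pérez-Hernández. It also covers pair interactions of order $r^{-\alpha}$ in the optimal range $\alpha>2$. In these two cases we show that correlations decay exponentially and as $r^{-\alpha}$, respectively. We also obtain a Bernstein inequality for extensive observables.

**Keywords:** quantum spin chains, absence of phase transitions, centered moments, cumulant expansion

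**MSC:** 82B10, 82B20, 82B26, 60E15

## 1 Introduction

This paper establishes analyticity and decay of correlations, at all positive temperatures, for one-dimensional quantum spin systems with interactions of infinite range. Earlier proofs of analyticity for general quantum chains need a finite range, very fast decay, or a high temperature (see Section 2.3). We first recall the classical picture.

Let $\Phi=(\Phi_X)$ be a translation-invariant interaction on $\mathbb Z$, and let $H_\Lambda=\sum_{X\subset\Lambda}\Phi_X$. Its pressure is
$$
p(\beta\Phi)=\lim_{n\to\infty}n^{-1}\log\operatorname{Tr}e^{-\beta H_{[1,n]}} .
$$
For classical spins, Dobrushin [8] and Cassandro and Olivieri [7] proved that the pressure is analytic at every $\beta>0$ under a condition of the form
$$
\sum_{X\ni0}e^{\gamma|X|}(1+\operatorname{diam}X)\|\Phi_X\|<\infty\qquad\text{for some }\gamma>0. \tag{1}
$$
For pair interactions of order $r^{-\alpha}$, condition (1) means $\alpha>2$. Phase transitions do occur for $1<\alpha\le2$ [10, 12].

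For quantum spins, Araki [1] proved analyticity and exponential clustering when the range is finite. His proof uses the locality of $e^{zH}Ae^{-zH}$ for all complex $z$. For interactions with exponential tails, Pérez-García and Pérez-Hernández [24] obtained this locality in a strip, and hence exponential clustering above a threshold temperature. They left open whether such a chain can have a phase transition at a lower temperature. We show that it cannot, and more generally that the classical theorem holds for quantum chains under (1).

The argument adapts the route by which Durmus, Moulines, Naumov and Samsonov [9] obtain Bernstein inequalities for Markov chains. They express cumulants through the centered moments of Statulevičius [25], bound these using the loss of memory of the chain, and return to moments by the Leonov–Shiryaev formula [19]. A centered moment is an alternating sum over the ways of cutting an ordered product into independent pieces.

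Two changes are needed here. First, a quantum chain has no Markov property, so cutting has to be defined. We cut at a block of spins by replacing it with two independent copies, one coupled to each neighbour. Second, the bound in [9] gains only from the largest gap and gives $k$-th cumulants of order $(k!)^3$, which is too weak for convergence. We obtain one small factor for every block at which a cut is possible. No bound on the norm of $e^{zH}Ae^{-zH}$ at non-real times is used.

Section 2 states the results and compares them with the literature. Section 3 gives two examples. Section 4 contains the proofs, and Section 5 three auxiliary lemmas.

**Notations.** Each site of $\mathbb Z$ carries the space $\mathbb C^d$. For a finite $X\subset\mathbb Z$, $\mathcal A_X$ is the algebra of operators supported on $X$. The operator norm is $\|\cdot\|$ and the trace norm is $\|\cdot\|_1$. An *interaction* is a family $\Psi_X\in\mathcal A_X$ indexed by the nonempty finite sets. Its terms need not be self-adjoint. We put
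$$
\Psi(\Lambda)=\sum_{X\subset\Lambda}\Psi_X,\qquad \|\Psi\|_\gamma=\sup_x\sum_{X\ni x}e^{\gamma|X|}\|\Psi_X\| .
$$
For the self-adjoint interaction $\Phi$ and a finite set $\Lambda$, the Gibbs state is $\rho=e^{-\beta H_\Lambda}/\operatorname{Tr}e^{-\beta H_\Lambda}$. Its marginal on $V$ is $\rho_V$, and $\rho(A)=\operatorname{Tr}\rho A$. A set $X$ *crosses the cut* $(x,x+1)$ if $\min X\le x<\max X$.

## 2 Main results

### 2.1 Zero-free region and analyticity

We use the following form of (1), which does not require translation invariance.

**A1.** The terms $\Phi_X$ are self-adjoint. There are $\gamma>0$ and a nonincreasing summable sequence $(\Omega(r))_{r\ge0}$ such that, for all $x\in\mathbb Z$ and $r\ge0$,
$$
\sum_{X\ni x,\ \operatorname{diam}X\ge r}e^{\gamma|X|}\|\Phi_X\|\le\Omega(r).
$$

For a translation-invariant self-adjoint interaction, A1 is equivalent to (1). Given two further interactions $\Psi$ and $\Psi'$, set
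$$
Z_\Lambda(\Psi,\Psi')=\operatorname{Tr}\big[e^{-\beta H_\Lambda+\Psi(\Lambda)}\,e^{\Psi'(\Lambda)}\big].
$$

**Theorem 1.** *Assume A1 and let $\beta_0>0$. There is $\varepsilon>0$, depending only on $d,\gamma,\Omega,\beta_0$, such that the following holds for all $\beta\in(0,\beta_0]$ and all finite $\Lambda$. The function $Z_\Lambda$ has no zero in*
$$
\mathcal U=\{(\Psi,\Psi'):\ \|\Psi\|_\gamma\le\varepsilon,\ \|\Psi'\|_\gamma\le\varepsilon\}.
$$
*If two points of $\mathcal U$ differ only in terms indexed by sets that meet a set $V$, then the values of a continuous branch of $\log Z_\Lambda$ at these points differ by at most $\gamma|V|$.*

*Proof.* See Section 4.4.

The perturbations need no decay in the diameter. Complex temperatures correspond to taking $\Psi$ proportional to $\Phi$.

For translation-invariant interactions satisfying (1), the Gibbs states on $[-n,n]$ converge to the unique KMS state $\omega_\beta$; see [2, 17] and [4, Section 6.2].

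**Corollary 2.** *Let $\Phi$ be translation invariant and satisfy A1. Then $\beta\mapsto p(\beta\Phi)$ is real analytic on $(0,\infty)$, and so is $\beta\mapsto\omega_\beta(A)$ for every local observable $A$. If $\Psi_1,\dots,\Psi_k$ are translation-invariant self-adjoint interactions with $\|\Psi_i\|_\gamma<\infty$, then $p(\beta\Phi+\sum_i h_i\Psi_i)$ is real analytic in $(\beta,h)$ near $(0,\infty)\times\{0\}$.*

*Proof.* See Section 4.4.

The second argument of $Z_\Lambda$ controls the law of observables that do not commute with the Hamiltonian.

**Corollary 3.** *In the setting of Theorem 1, let $O=\Psi(\Lambda)$, where $\Psi$ is self-adjoint and $\|\Psi\|_\gamma\le1$. Let $\mathbb P$ be the law of a measurement of $O$ in the state $\rho$, with variance $\sigma^2>0$. Its cumulants satisfy $|\Gamma_k|\le\gamma|\Lambda|\,k!\,\varepsilon^{-k}$. For all $t\ge0$,*
$$
\mathbb P\big(|O-\rho(O)|\ge t\big)\le2\exp\Big\{-\frac{t^2/2}{\sigma^2+Bt}\Big\},\qquad B=\frac1\varepsilon\Big(1\vee\frac{2\gamma|\Lambda|}{\varepsilon^2\sigma^2}\Big).
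$$
*This probability is also at most $2e^{-ct^2/|\Lambda|}$, where $c>0$ depends only on $\gamma$ and $\varepsilon$.*

*Proof.* See Section 4.4.

### 2.2 Decay of correlations

We consider two decay conditions on a self-adjoint interaction.

**A2.** There are $\lambda,C_0>0$ such that $\sum_{X\ni x}e^{\lambda\operatorname{diam}X}\|\Phi_X\|\le C_0$ for all $x$.

**A3.** There are $\alpha>2$ and $\gamma,C_0>0$ such that $\sum_{X\ni x,y}e^{\gamma|X|}\|\Phi_X\|\le C_0(1+|x-y|)^{-\alpha}$ for all $x,y$, including $x=y$.

Each of them implies A1. Under A2, use $|X|\le1+\operatorname{diam}X$ and take $\gamma=\lambda/2$ and $\Omega(r)=C_0e^{\lambda/2}e^{-\lambda r/2}$. Under A3, a set of diameter at least $r$ containing $x$ has a point at distance at least $r/2$ from $x$. Hence $\Omega(r)=C(1+r)^{1-\alpha}$ is admissible.

**Theorem 4.** *Assume A2 and let $\beta>0$. There are $C,\xi>0$, depending only on $d,\lambda,C_0,\beta$, such that*
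$$
\|\rho_{V\cup V'}-\rho_V\otimes\rho_{V'}\|_1\le Ce^{-R/\xi}
$$
*for all finite $\Lambda$, all integers $x$ and $R\ge1$, and all $V\subset\Lambda\cap(-\infty,x]$ and $V'\subset\Lambda\cap[x+R,\infty)$.*

**Theorem 5.** *Assume A3 and let $\beta>0$ and $\ell\ge0$. There is $C$, depending only on $d,\alpha,\gamma,C_0,\beta,\ell$, such that*
$$
\|\rho_{V\cup V'}-\rho_V\otimes\rho_{V'}\|_1\le C\operatorname{dist}(V,V')^{-\alpha}
$$
*for all finite $\Lambda$ and all disjoint $V,V'\subset\Lambda$ of diameter at most $\ell$.*

*Proof of both theorems.* See Section 4.5.

The left-hand sides bound $|\rho(AA')-\rho(A)\rho(A')|$ for all contractions $A\in\mathcal A_V$ and $A'\in\mathcal A_{V'}$. The bound in Theorem 4 does not depend on the sizes of $V$ and $V'$. We have not tracked how the constants depend on $\beta$.

### 2.3 Related works

Araki's transfer operator method [1] underlies most results at arbitrary temperature. These include the decay of mutual information [3] and the large deviation principle [22] for finite-range chains. The extension in [24] treats super-exponential tails at all temperatures, and exponential tails above a threshold. Corollary 2 and Theorem 4 settle the remaining temperatures.

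Bounded surface energy implies uniqueness of the KMS state [2, 17]. Uniqueness alone does not exclude singularities in higher derivatives of the pressure.

The closest result at low temperature is due to Kimura and Kuwahara [16]. They prove clustering for few-body interactions decaying faster than $r^{-2}$, with explicit dependence on $\beta$. Their rates are slower than the decay of the interaction; for exponential tails they are stretched exponential. Theorems 4 and 5 remove this loss. Our Lemma 14 is a qualitative version of their theorem, and its proof follows their combination of quantum belief propagation [14] with positivity. See [6] for further uses of belief propagation.

At high temperature, cluster expansions give analyticity and deviation bounds in all dimensions [21, 23]. Relations between zero-freeness, clustering and algorithms are studied in [13]. We know of no earlier proof of analyticity at all temperatures under A2, or under A3.

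Treating the tail of the interaction as a small perturbation of a chain of long blocks is the strategy of [7] in the classical case. Estimating Dyson series by Hölder's inequality is standard. The new step is the bound on centered moments in Lemma 10.

## 3 Applications

**Long-range Heisenberg chains.** Let $\sigma^1,\sigma^2,\sigma^3$ be the Pauli matrices. Consider
$$
H_\Lambda=\sum_{x<y}\sum_{a=1}^3J^a_{xy}\sigma^a_x\sigma^a_y+\sum_x\sum_{a=1}^3h^a_x\sigma^a_x ,
$$
with real coefficients such that $|J^a_{xy}|\le|x-y|^{-\alpha}$ and $|h^a_x|\le h$.

**Proposition 6.** *If $\alpha>2$, then A3 holds with $\gamma=1$ and a constant $C_0$ depending only on $\alpha$ and $h$.*

*Proof.* The sum in A3 is at most $3e^2|x-y|^{-\alpha}$ if $x\ne y$. It is at most $3eh+6e^2\sum_{r\ge1}r^{-\alpha}$ if $x=y$. ∎

Theorems 1 and 5 therefore hold uniformly over all such couplings, whether ordered or disordered. The Ising ferromagnet with couplings $|x-y|^{-\alpha}$ shows that both are sharp. For $1<\alpha\le2$ it is spontaneously magnetized at low temperature [10, 12], so its pressure is not differentiable in the field. For every $\alpha$, Griffiths' inequality gives $\rho(\sigma^3_x\sigma^3_y)\ge\tanh(\beta|x-y|^{-\alpha})$.

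**Fermionic chains.** Consider spinless fermions on $\mathbb Z$ with an even self-adjoint interaction that satisfies the inequality in A2.

**Proposition 7.** *Its Jordan–Wigner image satisfies A2 with $\lambda/2$ in place of $\lambda$. If the interaction is translation invariant, its pressure is analytic at every $\beta>0$.*

*Proof.* An even term on $X$ becomes an operator of the same norm on $[\min X,\max X]$. If this interval contains $x$ and $\min X=x-i$, then $\operatorname{diam}X\ge i$. The new sum in A2 is thus at most $C_0\sum_{i\ge0}e^{-\lambda i/2}$. Now apply Corollary 2. ∎

## 4 Proofs

Replacing $\Phi$ by $\beta\Phi$ and $\Omega$ by $\beta_0\Omega$, we take $\beta=1$. We may also enlarge $\Lambda$ to any interval containing it, by adding spins that do not interact. This multiplies $Z_\Lambda$ by a constant and leaves the marginals unchanged.

Classifying the sets that cross a given cut by their leftmost point gives
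$$
\sum_{X\text{ crosses the cut},\ \operatorname{diam}X>r}e^{\gamma|X|}\|\Phi_X\|\le T(r):=\sum_{i\ge1}\Omega\big(i\vee(r+1)\big). \tag{2}
$$
Since $\Omega$ is nonincreasing and summable, $T(r)\to0$ as $r\to\infty$. We put $J=T(0)$ and $v=2\gamma^{-1}\sum_{r\ge0}\Omega(r)$.

### 4.1 Time-ordered moments

A *list* $q$ is a finite family of pairs $(s_i,C_i)$, where the $C_i$ are operators and the $s_i\in[0,2]$ are distinct times. Order it so that $s_1<\dots<s_n$, and put $\bar s=s\wedge1$. For a self-adjoint operator $K$, define
$$
\langle q\rangle_K=\operatorname{Tr}\big[e^{-\bar s_1K}C_1e^{-(\bar s_2-\bar s_1)K}C_2\cdots C_ne^{-(1-\bar s_n)K}\big].
$$
Times in $(1,2]$ serve only to order operators placed at the end of the product. Hölder's inequality for Schatten norms gives
$$
|\langle q\rangle_K|\le\operatorname{Tr}e^{-K}\prod_i\|C_i\|. \tag{3}
$$
The same bound holds for complex time increments that have nonnegative real parts and sum to $1$. Dyson's formula reads
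$$
\langle q\rangle_{K+h}=\sum_{m\ge0}\frac{(-1)^m}{m!}\int_{[0,1]^m}\big\langle q\cup\{(u_l,h)\}_{l\le m}\big\rangle_K\,du. \tag{4}
$$
Finally, $\langle q\rangle_K$ factorizes when $K$ is a sum of operators acting on different tensor factors and each $C_i$ is a tensor product.

Fix $r\ge1$ and $L\ge8r$. Let $B$ be an interval with at least $L$ sites, and add a constant to $H_B$ so that $\operatorname{Tr}e^{-H_B}=1$. Let $q^-$ and $q^+$ be lists with times in $(0,1)$. Their operators are contractions supported on the first $r$ sites and on the last $r$ sites of $B$, respectively. Set
$$
\Delta_B(q^-,q^+)=\langle q^-\cup q^+\rangle_{H_B}-\langle q^-\rangle_{H_B}\langle q^+\rangle_{H_B}.
$$
This quantity vanishes if either list is empty.

**Lemma 8.** *Let $m$ be the total length of the two lists and $s$ their latest time. Then $|\Delta_B(q^-,q^+)|\le\chi_L(m,s)$. Here $\chi_L\le2$ depends only on $L,r,\gamma,\Omega$, and $\chi_L(m,s)\to0$ as $L\to\infty$ for fixed $r,m,s$.*

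*Proof.* In the three traces defining $\Delta_B$, replace each time $s_i$ by $zs_i$, so that the last factor becomes $e^{-(1-zs_n)H_B}$. This gives an entire function $F$ with $F(1)=\Delta_B$. By (3), $|F|\le2$ on the strip $0\le\operatorname{Re}z\le1/s$.

At $z=\mathrm it$, each trace is the Gibbs expectation of an ordered product of the operators $e^{-\mathrm its_iH_B}C_ie^{\mathrm its_iH_B}$. Let $|t|\le1$. By Lemma 13 with $\ell=\lfloor L/4\rfloor$, each of these operators is within $8re^v/L$ of a contraction supported on the first, or on the last, $r+\ell$ sites.

These two regions are at distance at least $L/4$, so the left and right approximations commute. Lemma 14 now gives
$$
|F(\mathrm it)|\le\kappa(L/4)+16\,m\,re^v/L\qquad(|t|\le1).
$$
The point $1$ is interior to the strip. Let $\mathfrak h(s)>0$ be the harmonic measure of the segment $\mathrm i[-1,1]$ seen from this point. The two-constants theorem gives the claim with
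$$
\chi_L(m,s)=2\big(1\wedge\{\kappa(L/4)+16\,m\,re^v/L\}\big)^{\mathfrak h(s)}. \qquad ∎
$$

### 4.2 Centered moments of a chain of blocks

Divide the interval $\Lambda$ into consecutive *blocks* $B_1,\dots,B_N$, each with at least $L$ sites. For $X\subset\Lambda$, let $\bar X$ be the set of indices of the blocks that $X$ meets. The terms of $H_\Lambda$ are of three kinds.

- The terms inside $B_j$ sum to $H_j$.
- The terms of diameter at most $r$ that cross the cut between $B_j$ and $B_{j+1}$ sum to $h_j$.
- All other terms are called *long*.

A long term meeting $B_j$ crosses one of the two cuts that bound $B_j$. Hence, whatever the lengths of the blocks,
$$
\sum_{X\text{ long},\ j\in\bar X}e^{\gamma|X|}\|\Phi_X\|\le2T(r). \tag{5}
$$
Add constants, first to the $H_j$ and then to the $h_j$, so that
$$
\operatorname{Tr}e^{-H_j}=1,\qquad\operatorname{Tr}e^{-(H_j+H_{j+1}+h_j)}=1 . \tag{6}
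$$
The traces are over one block and two blocks, respectively. The constant added to $h_j$ is at most $J$ in absolute value, so now $\|h_j\|\le2J$. Put $K=\sum_jH_j+\sum_jh_j$.

For $Q\subset\{1,\dots,N\}$, define a new system by *doubling* every block $j\notin Q$. This block is replaced by two copies $j^-$ and $j^+$, each with Hamiltonian $H_j$. The term $h_{j-1}$ acts on $j^-$ and the term $h_j$ acts on $j^+$. Let $K_Q$ be the resulting Hamiltonian, so that $K_{\{1,\dots,N\}}=K$.

The new system splits into independent segments at the doubled blocks. By (6), a segment made only of copies has partition function $1$.

From now on, every operator of a list comes with a declared set of blocks on which it acts. Let $S=S(q)$ be the union of these sets. For $S\subset P$, define the moment and the *centered moment* by
$$
M_P(q)=\langle q\rangle_{K_P},\qquad\overline M_P(q)=\sum_{S\subset Q\subset P}(-1)^{|P\setminus Q|}M_Q(q).
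$$
Thus $\overline M_P(q)$ is the alternating sum over all ways of cutting the chain at the blocks of $P\setminus S$. Möbius inversion gives
$$
M_P(q)=\sum_{S\subset Q\subset P}\overline M_Q(q). \tag{7}
$$
Note that $M_\emptyset(\emptyset)=1$.

**Lemma 9.** *If $\operatorname{dist}(P_1,P_2)\ge2$ and $S(q_l)\subset P_l$ for $l=1,2$, then*
$$
\overline M_{P_1\cup P_2}(q_1\cup q_2)=\overline M_{P_1}(q_1)\,\overline M_{P_2}(q_2).
$$

*Proof.* Let $S(q_l)\subset Q_l\subset P_l$. No segment of the system $K_{Q_1\cup Q_2}$ meets both $Q_1$ and $Q_2$. The segments meeting $Q_l$ are the same as in $K_{Q_l}$, and all other segments contribute $1$. Hence $M_{Q_1\cup Q_2}(q_1\cup q_2)=M_{Q_1}(q_1)M_{Q_2}(q_2)$. Take the alternating sum. ∎

The next lemma is the main estimate.

**Lemma 10.** *There is $\theta=\theta(r,L)$, depending also on $d,\gamma,\Omega$, such that $\theta\to0$ as $L\to\infty$ for fixed $r$, and the following holds. If $\theta\le1$, then for every list $q$ and every $P\supset S=S(q)$,*
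$$
|\overline M_P(q)|\le(1+\theta)^{|S|}\,\theta^{|P\setminus S|}\prod_i\|C_i\|. \tag{8}
$$

*Proof.* The operator $h_e$ acts on the $2r$ sites around the cut $e$. Expand it in the orthonormal basis of Weyl unitaries:
$$
h_e=\sum_\iota c_{e,\iota}\,W_\iota\otimes W'_\iota,\qquad\sum_\iota|c_{e,\iota}|\le J_r:=2Jd^{4r}.
$$
Here $W_\iota$ acts on the left of the cut and $W'_\iota$ on the right. By (4), the term $h_e$ can be removed from the Hamiltonian at the price of an integration over *histories* $\pi_e=((u_1,\iota_1),\dots,(u_m,\iota_m))$. A history inserts $W_{\iota_l}\otimes W'_{\iota_l}$ at time $u_l$. The complex measure $\mu_e$ on histories has density $(-1)^m(m!)^{-1}\prod_lc_{e,\iota_l}$, so its total variation is at most $e^{J_r}$.

The histories on the two sides of $B_j$ determine lists $q^-$ and $q^+$ in that block. Write $\Delta_j(\pi_{j-1},\pi_j)$ for the corresponding value of $\Delta_{B_j}$. For $j=1$ and $j=N$ this value is zero. By Lemma 8,
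$$
\iint|\Delta_j|\,d|\mu_{j-1}|\,d|\mu_j|\le\delta:=\sum_{m,m'\ge1}\frac{J_r^{m+m'}}{m!\,m'!}\int_{[0,1]^{m+m'}}\chi_L\big(m+m',\max_lu_l\big)\,du .
$$
Dominated convergence shows that $\delta\to0$ as $L\to\infty$. Set $\theta=2e^{2J_r+4J}\delta^{1/2}$. If $\theta\le1$, then $\delta\le1$.

Let $D=P\setminus S$, and let $E$ be the set of cuts adjacent to a block of $D$. Then $|E|\le2|D|$. In each moment $M_Q(q)$ with $S\subset Q\subset P$, expand the terms $h_e$ for $e\in E$, and only those.

Once the histories are fixed, each block $j\in D$ is decoupled from the rest of the system. It contributes $\langle q^-\cup q^+\rangle_{H_j}$ if $j\in Q$, and $\langle q^-\rangle_{H_j}\langle q^+\rangle_{H_j}$ otherwise.

The rest of the system does not depend on $Q$. It consists of the blocks of $S$ and the copies of the blocks outside $P$. Its Hamiltonian $K'$ is the sum of their block Hamiltonians and of the $h_e$ with $e\notin E$. It carries a list $q'$, formed by $q$ and by unitaries coming from the histories. The alternating sum over $Q$ therefore gives
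$$
\overline M_P(q)=\int\langle q'\rangle_{K'}\prod_{j\in D}\Delta_j(\pi_{j-1},\pi_j)\prod_{e\in E}d\mu_e(\pi_e). \tag{9}
$$

We have $K_S=K'+\sum_{j\in D}(H_{j^-}+H_{j^+})+\sum_{e\in E}h_e$. Together with (3), (6) and $\|h_e\|\le2J$, this gives
$$
|\langle q'\rangle_{K'}|\le\operatorname{Tr}e^{-K'}\prod_i\|C_i\|\le e^{4J|D|}M_S(\emptyset)\prod_i\|C_i\| .
$$
At least half of the indices in $D$ have the same parity, and the corresponding factors $\Delta_j$ depend on disjoint pairs of histories. Integrate these factors and bound the others by $2$. This yields
$$
\int\prod_{j\in D}|\Delta_j|\prod_{e\in E}d|\mu_e|\le2^{|D|}e^{2J_r|D|}\delta^{|D|/2}.
$$
Consequently,
$$
|\overline M_P(q)|\le\theta^{|D|}M_S(\emptyset)\prod_i\|C_i\| .
$$

For the empty list this says $|\overline M_Q(\emptyset)|\le\theta^{|Q|}$. By (7) applied to the empty list, $M_S(\emptyset)\le\sum_{Q\subset S}\theta^{|Q|}=(1+\theta)^{|S|}$. This proves (8). ∎

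### 4.3 From centered moments to the logarithm of the partition function

For each nonempty $Y\subset\{1,\dots,N\}$, let $U_Y$ and $U'_Y$ be operators on the blocks of $Y$. Choose numbers $u(Y)\ge\|U_Y\|+\|U'_Y\|$ and costs $c(Y)\ge0$. Put $a=\gamma/3$ and
$$
\Xi=\operatorname{Tr}\big[e^{-K+\sum_YU_Y}\,e^{\sum_YU'_Y}\big].
$$
Let $U_Y(s)$ equal $U_Y$ on $[0,1]$ and $U'_Y$ on $(1,2]$. Dyson's formula and the exponential series give
$$
\Xi=\sum_{n\ge0}\frac1{n!}\sum_{Y_1,\dots,Y_n}\int_{[0,2]^n}\langle q\rangle_K\,ds,\qquad q=\{(s_l,U_{Y_l}(s_l))\}_{l\le n}, \tag{10}
$$
with $S(q)=\bigcup_lY_l$. The series converges absolutely by (3).

Call two sets of indices *adjacent* if their distance is at most $1$. To a pair $(q,P)$ with $P\supset S$ we attach the family formed by $Y_1,\dots,Y_n$ and the singletons $\{j\}$, $j\in P\setminus S$. The pair is *connected* if this family is connected for adjacency. For $P\ne\emptyset$, set
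$$
w(P)=\sum_{n\ge0}\frac1{n!}\sum_{\substack{Y_1,\dots,Y_n\\(q,P)\text{ connected}}}\int_{[0,2]^n}\overline M_P(q)\,ds . \tag{11}
$$
Insert (7) in (10) and split each pair $(q,P)$ into connected components. Lemma 9 and the multinomial formula give
$$
\Xi=\sum_{\{P_1,\dots,P_k\}\text{ pairwise non-adjacent}}\ \prod_{l=1}^kw(P_l). \tag{12}
$$

Define $w_c(P)$ by replacing the integral in (11) with
$$
\prod_lu(Y_l)e^{a|Y_l|+c(Y_l)}\prod_{j\in P\setminus S}\theta e^{c(\{j\})}. \tag{13}
$$
Suppose that $\theta\le1$ and $1+\theta\le e^a$. By Lemma 10, each integral in (11) is at most (13) times $e^{-\sum c}$, where the sum runs over the attached family. In particular $|w|\le w_c$.

Let $\varphi(P_1,\dots,P_k)=(k!)^{-1}\sum_G(-1)^{\#\text{edges}(G)}$. The sum is over the connected graphs $G$ on $\{1,\dots,k\}$ whose edges join adjacent sets only.

**Lemma 11.** *Suppose that, for every $j$,*
$$
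\theta e^{\gamma+c(\{j\})}+\sum_{Y\ni j}u(Y)e^{\gamma|Y|+c(Y)}<\gamma/9 . \tag{14}
$$
*Then*
$$
\Xi=\exp\Big\{\sum_{k\ge1}\sum_{P_1,\dots,P_k}\varphi(P_1,\dots,P_k)\prod_lw(P_l)\Big\}, \tag{15}
$$
*and, for every $j$,*
$$
\sum_{k\ge1}\ \sum_{P_1,\dots,P_k:\ j\in\bigcup_lP_l}|\varphi(P_1,\dots,P_k)|\prod_lw_c(P_l)\le\gamma/9 . \tag{16}
$$

*Proof.* Condition (14) implies $\theta\le1$ and $1+\theta\le e^a$. Apply Lemma 15 with
$$
\nu(Y)=u(Y)e^{2a|Y|+c(Y)}+\theta e^{a+c(Y)}\mathbf 1_{\{|Y|=1\}} .
$$
The size of $P$ is at most the sum of the sizes of the members of the attached family. Hence
$$
\sum_{P\ni j}w_c(P)e^{a|P|}\le\sum_{Y\ni j}\nu(Y)e^{a|Y|}<a/3 . \tag{17}
$$
A set adjacent to $P$ contains one of at most $3|P|$ indices. So $\sum_{P'\text{ adjacent to }P}w_c(P')e^{a|P'|}<a|P|$ for all $P$.

This is the Kotecký–Preiss condition [18]. In the form given in [11, Section 5.4], their theorem states that under this condition the sum (12) equals (15) for all weights with $|w|\le w_c$, and that for every $P_1$
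$$
\sum_{k\ge1}k\sum_{P_2,\dots,P_k}|\varphi(P_1,\dots,P_k)|\prod_{l\ge2}w_c(P_l)\le e^{a|P_1|}.
$$
Multiply by $w_c(P_1)$, sum over $P_1\ni j$ and use (17). This gives (16). ∎

### 4.4 Proof of Theorem 1 and Corollaries 2 and 3

*Proof of Theorem 1.* First choose $r$ such that $2T(r)\le\gamma/30$. Then choose $L\ge8r$ such that $\theta e^\gamma\le\gamma/30$. Finally, put $\varepsilon=\gamma/(60L)$.

Discard the terms not supported in $\Lambda$, and enlarge $\Lambda$ to a union of consecutive blocks of length $L$. Set
$$
U_Y=\sum_{\bar X=Y}\big(\Psi_X-\Phi_X\mathbf 1_{\{X\text{ long}\}}\big),\qquad U'_Y=\sum_{\bar X=Y}\Psi'_X .
$$
Then $Z_\Lambda$ is a positive constant times $\Xi$. Take $u(Y)=\|U_Y\|+\|U'_Y\|$ and $c=0$. Since $|\bar X|\le|X|$, inequality (5) bounds the left side of (14) by
$$
\theta e^\gamma+2T(r)+2L\varepsilon\le\gamma/10 .
$$
Lemma 11 shows that $Z_\Lambda\ne0$ on $\mathcal U$.

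The exponent in (15) is a power series in finitely many weights, and the Kotecký–Preiss condition holds strictly. The exponent is therefore continuous on $\mathcal U$. It differs by a constant from any continuous branch of $\log Z_\Lambda$.

A change in the terms that meet $V$ affects $w(P)$ only if $P$ contains a block meeting $V$. There are at most $|V|$ such blocks. By (16), the exponent changes by at most $2\gamma|V|/9$. ∎

*Proof of Corollary 2.* Fix $\beta>0$ and take $\Psi=-(\beta'-\beta)\Phi-\sum_ih_i\Psi_i$, with $(\beta',h)$ in a small complex neighbourhood of $(\beta,0)$. By Theorem 1 with $V=[1,n]$, the functions $n^{-1}\log Z_{[1,n]}(\Psi,0)$ are holomorphic and uniformly bounded there. At real points they converge to the pressure [4, Section 6.2]. Vitali's theorem shows that the limit is holomorphic.

Now let $A\in\mathcal A_X$ with $\|A\|\le1$, and let $h=0$. Let $\Psi'$ consist of the single term $zA$, with $|z|\le\varepsilon e^{-\gamma|X|}$. Apply Theorem 1 with $V$ equal to one site of $X$. Cauchy's estimate in $z$ gives, for $\Lambda\supset X$,
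$$
\big|\operatorname{Tr}(e^{-\beta'H_\Lambda}A)\big/\operatorname{Tr}e^{-\beta'H_\Lambda}\big|\le\gamma e^{\gamma|X|}/\varepsilon .
$$
Vitali's theorem applies again. ∎

*Proof of Corollary 3.* We have $\mathbb Ee^{zO}=Z_\Lambda(0,z\Psi)/Z_\Lambda(0,0)$. For $|z|\le\varepsilon$, its logarithm is holomorphic and bounded by $\gamma|\Lambda|$. Cauchy's estimate gives the bound on $\Gamma_k$.

It follows that $|\Gamma_k|\le(k!/2)\sigma^2B^{k-2}$ for all $k\ge2$. Summing the cumulant series gives, for real $|z|<1/B$,
$$
\log\mathbb Ee^{z(O-\rho(O))}\le\frac{\sigma^2z^2}{2(1-B|z|)}.
$$
Chernoff's bound with $|z|=t/(\sigma^2+Bt)$ proves the first inequality.

The same logarithm is at most $2\gamma|\Lambda|z^2/\varepsilon^2$ when $|z|\le\varepsilon/2$. For larger real $|z|$ it is at most $2|\Lambda||z|\le4|\Lambda|z^2/\varepsilon$, because $\|O\|\le|\Lambda|$. These two bounds give the second inequality. ∎

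### 4.5 Proof of Theorems 4 and 5

Put $u_0(Y)=\sum_{X\text{ long},\ \bar X=Y}\|\Phi_X\|$. This vanishes when $|Y|=1$.

**Lemma 12.** *Let $f:\{1,\dots,N\}\to\mathbb R$ satisfy $|f(j+1)-f(j)|\le b$, and put $c(Y)=b+\max_Yf-\min_Yf$. Suppose that*
$$
\theta e^{\gamma+b}\le\gamma/30,\qquad\sup_j\sum_{Y\ni j}u_0(Y)e^{\gamma|Y|+c(Y)}\le\gamma/30 . \tag{18}
$$
*Then, for $i\ne i'$,*
$$
\|\rho_{B_i\cup B_{i'}}-\rho_{B_i}\otimes\rho_{B_{i'}}\|_1\le100\,\gamma^{-1}e^{2\gamma+2b}\,e^{-|f(i)-f(i')|}.
$$

*Proof.* Let $A$ and $A'$ be contractions on $B_i$ and $B_{i'}$. Let $U_Y$ be minus the sum of the long terms with $\bar X=Y$. Take $U'_{\{i\}}=zA$ and $U'_{\{i'\}}=z'A'$, where $|z|,|z'|\le z_0:=(\gamma/30)e^{-\gamma-b}$. All other $U'_Y$ are zero.

Condition (14) holds with $u(\{i\})=u(\{i'\})=z_0$ and $u=u_0$ otherwise. The coefficient of $zz'$ in $\log\Xi$ is $\rho(AA')-\rho(A)\rho(A')$.

Expand the weights in (15) according to (11), and keep the terms in which $A$ and $A'$ each appear exactly once. In a nonzero term, the attached families together form a connected family that meets both $i$ and $i'$. Following a path in this family from $i$ to $i'$ shows that its total cost is at least $|f(i)-f(i')|$.

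Each such term is bilinear in $(A,A')$, so it defines a linear functional on $\mathcal A_{B_i\cup B_{i'}}$. There are two cases.

- The operators $A$ and $A'$ belong to the same list. They are then its only operators with times in $(1,2]$, and they combine into the single operator $A\otimes A'$. The bound (8) applies with any operator on $B_i\cup B_{i'}$ in its place.
- They belong to different lists. The functional is then a tensor product of two functionals. Its norm is the product of their norms, and (8) applies to each.

In both cases, the norm of the functional is at most $z_0^{-2}e^{-|f(i)-f(i')|}$ times the corresponding term in the expansion of (16). Sum these bounds, using (16) with $j=i$. The norm of a functional is the trace norm of its density, so the claim follows. ∎

*Proof of Theorem 4.* Take $\gamma=\lambda/2$ and $L\ge4/\lambda$. Let $B_1$ consist of all sites of $\Lambda$ up to $x$. Follow it with $\lfloor(R-1)/L\rfloor$ blocks of length $L$, and let $B_N$ contain all the remaining sites. Enlarge $\Lambda$ if necessary, so that $B_1$ and $B_N$ have at least $L$ sites. Then $V\subset B_1$, $V'\subset B_N$ and $N-1\ge R/L$.

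Take $f(j)=j$ and $b=1$. Since $\operatorname{diam}\bar X\le1+\operatorname{diam}X/L$,
$$
e^{\gamma|\bar X|+c(\bar X)}\le e^{2+\lambda/2}e^{3\lambda\operatorname{diam}X/4}.
$$
Argue as for (2) and (5), using A2. The second quantity in (18) is then at most
$$
2C_0e^{2+\lambda/2}\sum_{i\ge1}e^{-\lambda(i\vee(r+1))/4}.
$$
Choose $r$ so that this is at most $\gamma/30$. Then choose $L$ so that the first condition in (18) holds. Lemma 12 gives the theorem with $\xi=L$, because partial traces contract the trace norm. ∎

*Proof of Theorem 5.* Take blocks of a common length $L>2\ell$. At most $2\ell$ of the $L$ translates of this partition cut through $V$ or $V'$. We may therefore assume that $V\subset B_i$ and $V'\subset B_{i'}$. If $i=i'$, then $\operatorname{dist}(V,V')\le L$ and the trivial bound $2$ suffices. So let $i\ne i'$.

For $k\ne k'$ and $m=|k-k'|$, we have
$$
\sum_{Y\ni k,k'}u_0(Y)e^{\gamma|Y|}\le\zeta m^{-\alpha},\qquad\zeta=T(r)\vee2^\alpha C_0L^{2-\alpha}. \tag{19}
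$$
For $m=1$ this follows from (2). For $m\ge2$, sum A3 over the $L^2$ pairs of sites, whose distances are at least $mL/2$.

Write $[k]=1+|k|$, and take
$$
f(k)=\frac\alpha2\log\frac{[k-i]}{[k-i']},\qquad b=\alpha .
$$
Then $f(i')-f(i)=\alpha\log[i-i']$. For $k\ne k'$,
$$
e^{f(k)-f(k')}\le\Big(1+\frac m{[k'-i]}\Big)^{\alpha/2}\Big(1+\frac m{[k-i']}\Big)^{\alpha/2}\le2^\alpha\big(1+m^\alpha g(k,k')\big),
$$
where
$$
g(k,k')=\big(m[k'-i]\big)^{-\alpha/2}+\big(m[k-i']\big)^{-\alpha/2}+\big([k'-i][k-i']\big)^{-\alpha/2}.
$$
Since $\alpha/2>1$, the sum of $g$ over all pairs $k\ne k'$ is bounded by a constant depending only on $\alpha$. Moreover,
$$
e^{c(Y)}\le(2e)^\alpha\Big(1+\sum_{k\ne k'\in Y}|k-k'|^\alpha g(k,k')\Big).
$$
By (5) and (19), the second quantity in (18) is at most $C_\alpha(T(r)+\zeta)$.

Choose $r$ large and then $L$ large, so that (18) holds. This is possible because $\alpha>2$. Lemma 12 gives the bound $C[i-i']^{-\alpha}$, and $[i-i']\ge\operatorname{dist}(V,V')/L$. ∎

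## 5 Auxiliary proofs

For $W\subset\Lambda$, let $\mathbb E_W$ be the normalized partial trace onto $\mathcal A_W$. It is a contraction and preserves self-adjointness.

**Lemma 13.** *Assume A1. Let $K=\sum_{X\subset\Lambda}\vartheta_X\Phi_X$ with $\vartheta_X\in[0,1]$. Let $A\in\mathcal A_Y$ and $A(t)=e^{\mathrm itK}Ae^{-\mathrm itK}$. If $W$ contains all sites of $\Lambda$ within distance $\ell$ of $Y$, then*
$$
\|A(t)-\mathbb E_WA(t)\|\le2\|A\|\,|Y|\,e^{v|t|}/(1+\ell).
$$

*Proof.* Let $U$ be a unitary supported on $\Lambda\setminus W$. The Lieb–Robinson expansion [15, 20] states that
$$
\|[A(t),U]\|\le2\|A\|\sum_{n\ge1}\frac{(2|t|)^n}{n!}\sum_{X_1,\dots,X_n}\prod_l\|\Phi_{X_l}\| .
$$
Here $X_1$ meets $Y$, consecutive sets intersect, and $X_n$ meets $\Lambda\setminus W$. Every such chain satisfies $\prod_l(1+\operatorname{diam}X_l)\ge1+\ell$. Also, by A1 and $|X|\le\gamma^{-1}e^{\gamma|X|}$,
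$$
\sup_x\sum_{X\ni x}|X|(1+\operatorname{diam}X)\|\Phi_X\|\le v/2 .
$$
The inner sum is therefore at most $|Y|(v/2)^n/(1+\ell)$. Finally, $\mathbb E_WA(t)$ is the Haar average of $UA(t)U^*$, as in [5]. ∎

**Lemma 14.** *Assume A1 and let $\beta=1$. There is a nonincreasing function $\kappa$, depending only on $\gamma$ and $\Omega$, such that $\kappa(R)\to0$ as $R\to\infty$ and*
$$
|\rho(AA')-\rho(A)\rho(A')|\le\kappa(R)
$$
*for every interval $\Lambda$ and all contractions $A$ and $A'$ supported in $(-\infty,x]$ and $[x+R,\infty)$, respectively.*

*Proof.* We may assume that $[x,x+R]\subset\Lambda$. Fix $n\ge1$ and put $\ell=\lfloor R/(4n+4)\rfloor$. Choose $n$ cuts such that the windows $W_1,\dots,W_n$ of $2\ell$ sites centered at them are disjoint and lie in $(x,x+R)$.

Assign each term that crosses one of these cuts to the leftmost one it crosses. This gives $H_\Lambda=H^0+k_1+\dots+k_n$ with $\|k_i\|\le J$. The Gibbs state $\rho^0$ of $H^0$ is a product state across each of the cuts.

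We add the $k_i$ one at a time by quantum belief propagation [14]. Let $K_u=H^0+k_1+\dots+k_{i-1}+uk_i$. The probability density $\psi(t)=(2/\pi)\log\coth(\pi|t|/2)$ has Fourier transform $\tanh(y/2)/(y/2)$. Comparing matrix elements in an eigenbasis of $K_u$ gives
$$
\frac d{du}e^{-K_u}=-\tfrac12\big(\phi_ue^{-K_u}+e^{-K_u}\phi_u\big),\qquad\phi_u=\int\psi(t)\,e^{\mathrm itK_u}k_ie^{-\mathrm itK_u}\,dt .
$$
Let $\eta_i$ be the value at $u=1$ of the solution of $\eta'=-\tfrac12\phi_u\eta$ with $\eta(0)=1$. Then $e^{-K_1}=\eta_ie^{-K_0}\eta_i^*$. Define $\tilde\eta_i\in\mathcal A_{W_i}$ in the same way, with $\mathbb E_{W_i}\phi_u$ in place of $\phi_u$. Both operators and their inverses have norm at most $e^{J/2}$.

For $1\le r\le\ell$, split $k_i$ into the terms of diameter at most $r$ and the remaining terms. By (2) and Lemma 13,
$$
\|\phi_u-\mathbb E_{W_i}\phi_u\|\le2T(r)+\int\psi(t)\Big(2J\wedge\frac{4rJe^{v|t|}}{1+\ell-r}\Big)dt .
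$$
Let $\ell\to\infty$ and then $r\to\infty$. Duhamel's formula shows that $\|\eta_i-\tilde\eta_i\|\to0$ as $R\to\infty$, uniformly in $\Lambda$, $x$ and $\Phi$.

Put $G_i=\tilde\eta_i^*\tilde\eta_i$ and $G=\prod_iG_i$. The $G_i$ have disjoint supports, commute with $A$ and $A'$, and satisfy $e^{-J}\le G_i\le e^J$. For fixed $n$ and $C\in\{A,A',AA'\}$, we obtain
$$
\rho(C)=\rho^0(CG)/\rho^0(G)+o(1)\qquad(R\to\infty),
$$
with the same uniformity. Up to $o(1)$, the covariance is therefore
$$
\rho^0(G)^{-2}\,(\rho^0\otimes\rho^0)\Big((A\otimes1-1\otimes A)(A'\otimes1)\prod_i(G_i\otimes G_i)\Big).
$$

Write $G_i\otimes G_i=e^{-2J}+F_i$. Then $0\le F_i\le(1-e^{-4J})\,G_i\otimes G_i$. Expand the product. A term that takes the constant $e^{-2J}$ at some cut factorizes across that cut. Its left factor changes sign when the two copies are exchanged, so the term vanishes.

Only the term containing $\prod_iF_i$ remains. This operator is positive and commutes with the factors involving $A$ and $A'$. The covariance is thus at most $2(1-e^{-4J})^n+o(1)$ in absolute value. Since $n$ is arbitrary, the supremum of all such covariances tends to $0$ as $R\to\infty$. Take this supremum as $\kappa(R)$. ∎

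**Lemma 15.** *Let $\nu\ge0$ be a function on the nonempty subsets of $\{1,\dots,N\}$, with $\sum_{Y\ni j}\nu(Y)e^{a|Y|}\le a/3$ for all $j$. Then*
$$
\sum_{n\ge1}\frac1{n!}\sum_{\substack{(Y_1,\dots,Y_n)\text{ connected}\\ j\in\bigcup_lY_l}}\ \prod_l\nu(Y_l)\le\sum_{Y\ni j}\nu(Y)e^{a|Y|}.
$$

*Proof.* Choose a member containing $j$ as a root, and choose a spanning tree of the adjacency graph. The left side is then at most $\sum_{Y\ni j}\nu(Y)t(Y)$. Here $t(Y)$ is the exponential generating sum over labelled trees with root $Y$, in which neighbouring vertices carry adjacent sets and each non-root vertex has weight $\nu$.

Let $t_h$ be this sum restricted to trees of height at most $h$. Then $t_0=1$ and
$$
t_{h+1}(Y)=\exp\Big\{\sum_{Y'\text{ adjacent to }Y}\nu(Y')t_h(Y')\Big\}.
$$
A set adjacent to $Y$ contains one of at most $3|Y|$ indices. Induction on $h$ gives $t_h(Y)\le e^{a|Y|}$. Let $h\to\infty$. ∎
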